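\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\newtheorem*{main}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[A rigid surface with $p_g=0$ and $K^2=6$]{Smoothings with Milnor number zero and a rigid surface with $p_g=0$, $K^2=6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

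\begin{abstract}
Smoothing singularities of Milnor number zero on a rational surface is a standard way to construct surfaces of general type with $p_g=0$ and little homology. The usual argument needs an obstruction group to vanish, which is impossible once $K^2\geq 5$. We carry out an obstructed smoothing with $K^2=6$. Three nodal cubics in characteristic $5$ give a rational surface with three singularities of type $\frac1{64}(1,7)$. Its universal $\Q$-Gorenstein deformation ring is a discrete valuation ring of characteristic zero, and the generic fibre is smooth. This yields an infinitesimally rigid complex surface with ample canonical class and the integral cohomology ring of a del Pezzo surface of degree six. All calculations can be checked by hand. We do not determine the fundamental group.
\end{abstract}
\maketitle

\section{Introduction}

A smoothing of a normal surface singularity has a Milnor number $\mu$, and lies on a component of the semi-universal base space of some dimension $\tau$. Wahl \cite{W2} compares these numbers by means of the sheaf $S_X$ of logarithmic derivations on a resolution $X$. His work was prompted by the case $\mu=0$, whose classification has recently been completed (\cite{BPSS}, \cite{PS}). The basic examples \cite{W1} are the cyclic quotients $\frac1{n^2}(1,na-1)$ with $(a,n)=1$, now called \emph{Wahl singularities}. They are smoothed by
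\begin{equation}\label{wahl}
\{x_1x_2=x_3^n+\sigma\}\big/\tfrac1n(1,-1,a),
\end{equation}
and here $\mu=0$ and $\tau=1$.

Much of the interest of these singularities is global, since smoothing them on a projective surface creates no rational homology. Let $W$ be a rational surface with $\ell$ Wahl singularities and $K_W$ ample, and let $X$ be its minimal resolution. Each singularity contributes one parameter, and Riemann--Roch gives (cf.\ \cite{RU}, Theorem 4.1)
\begin{equation}\label{count}
\ell+h^1(S_X)-h^2(S_X)=10-2K_W^2 .
\end{equation}
When $H^2(S_X)=0$, the local smoothings globalize. In this way Lee--Park \cite{LP} and Park--Park--Shin (\cite{PPS3}, \cite{PPS4}) obtained simply connected surfaces of general type with $p_g=0$ and $K^2\leq 4$. By \eqref{count}, the vanishing fails whenever $K_W^2\geq5$. Reyes and Urz\'ua \cite{RU} found surfaces $W$ with $K_W^2=5$, but left their smoothability open.

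We compute the obstructions for a particular $W$ with $K_W^2=6$, and deduce the

\begin{main}
There is a smooth complex projective surface $Y$ such that
\begin{enumerate}
\item $K_Y$ is ample, $p_g(Y)=q(Y)=0$, and $K_Y^2=6$;
\item $H_1(Y,\Z)=0$, so that $Y$ has the integral cohomology ring of $\PP^2$ blown up in three points;
\item $H^1(Y,\Theta_Y)=0$.
\end{enumerate}
\end{main}

The surfaces with $p_g=0$ and $K^2=6$ in the survey \cite{BCP} arise as coverings or quotients, and have torsion wherever $H_1$ is recorded. The closest earlier result is in the recent preprint \cite{Three}, which uses computer calculations to construct a \emph{simply connected} surface with $p_g=0$ and $K^2=6$, as a $6$-fold cyclic cover of a singular Godeaux surface. Our topological conclusion falls short of that one: we prove only that $\pi_1(Y)$ is perfect. What the present paper adds is infinitesimal rigidity, an explicit degeneration to a rational surface with Wahl singularities, and a proof that uses no computer.

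The degeneration takes place in mixed characteristic. Let $k=\overline{\mathbb F}_5$, and let $\Lambda$ be its ring of Witt vectors.

\begin{theorem*}[\ref{univ}]
There is a rational surface $W$ over $k$, with three singularities $\frac1{64}(1,7)$, $K_W$ ample and $K_W^2=6$, whose universal $\Q$-Gorenstein deformation ring is $\Lambda[\sqrt5]$. At each singularity the parameter $\sigma$ of \eqref{wahl} is $5$ times a unit.
\end{theorem*}

Thus $W$ has no $\Q$-Gorenstein smoothing in its own characteristic, but it has one in characteristic zero. The reason is a count of parameters. The right side of \eqref{count} is $-2$. However, $W$ has an automorphism of order $3$, for which the invariant part of the count is $0$, and the prime $5$ supplies one more parameter. The work lies in showing that the resulting one-dimensional family leaves characteristic $5$ and smooths the singularities.

Several ingredients are borrowed. Constructing a surface with $p_g=0$ from its reduction at a prime goes back to Mumford \cite{Mu}. Wahl singularities in positive and mixed characteristic were treated by Lee and Nakayama \cite{LN}, in the unobstructed case. Group actions were combined with $\Q$-Gorenstein smoothing in \cite{KLP}. That a deformation ring with few relations, finite modulo $p$, must have points in characteristic zero is familiar from the theory of Galois representations (e.g., \cite{KW}).

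We construct $W$ in Section 2 and find the cohomology of $S_X$ in Section 3. The invariant part of $H^2(S_X)$ has dimension two. Sections 4 and 5 compute three obstruction classes in it, which turn out to be pairwise independent. The theorems follow in Section 6.

\section{Three cubics in characteristic five}

Write $P=\PP^2_k$. The cubic $C$ with equation $F=xyz-x^3-y^3$ is parametrized by
$$\gamma(t)=(t,\ t^2,\ 1+t^3).$$
Its node $p_0=(0:0:1)$ has two branches: $t=0$, tangent to $y=0$, and $t=\infty$, tangent to $x=0$. Let
$$B=\begin{pmatrix}4&1&2\\3&0&1\\4&3&1\end{pmatrix},\qquad
B^{-1}=\begin{pmatrix}1&0&3\\3&3&1\\2&1&1\end{pmatrix}.$$
Both matrices have trace $0$, so $B^3=\det B=2$, and $B$ generates a group $G$ of order $3$ acting on $P$. Put $C_i=B^iC$, $\gamma_i=B^i\gamma$ and $p_i=B^ip_0$, for $i\in\Z/3$. With $e=t-2$, one finds
\begin{gather}
B\gamma(t)=\big(2e(1-e+e^2),\ e^2(1+e),\ 4+3e+4e^2+e^3\big),\label{Bg}\\
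F(B\gamma(t))=3(t-2)^8(t+1).\notag
\end{gather}
So $C_1$ passes smoothly through $p_0$, where it has contact of order $7$ with the branch $t=0$ of $C_0$. The two cubics have one further intersection, which is transversal, at $q_0=B\gamma(-1)=\gamma(1)$. The orbits of $p_0$ and $q_0$ are
$$(0:0:1),\ (2:1:1),\ (1:2:2)\quad\text{and}\quad(3:3:1),\ (1:0:1),\ (1:4:0).$$
These six points are distinct. Hence $C_0\cup C_1\cup C_2$ has three ordinary double points, and at each $p_i$ it has the \'etale local form $ab(b-a^7)=0$.

Blow up $p_0$ seven times, following the branch $t=0$, with exceptional curves $E_1,\dots,E_7$. Blow up $q_0$ once, with exceptional curve $E'$. Doing the same at the translates by $G$ gives $\rho:X\to P$. The proper transform $A$ of $C_0$ is smooth, with
$$A^2=9-4-6-7-1-1=-10 .$$
It meets $E_1$ at $t=\infty$, $E_7$ at $t=0$, a translate of $E_7$ at $t=2$, and translates of $E'$ at $t=\pm1$. The curves $A,E_1,\dots,E_6$ form a chain with self-intersections
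$$-10,\ -2,\ -2,\ -2,\ -2,\ -2,\ -2,$$
and its three translates are disjoint. Call their union $D$. The $(-1)$-curve $E_7$ meets $D$ once in each of $E_6$, $A$ and $BA$. The $(-1)$-curve $E'$ meets it once in each of $A$ and $BA$.

By \cite{Ar} there is a contraction $\pi:X\to W$ of $D$, with $W$ projective. A chain of smooth rational curves contracts to a toric singularity in any characteristic (\cite{LN}, Section 2). So $W$ has three singularities of type $\frac1{64}(1,7)$, and $H^1(\cO_W)=H^2(\cO_W)=0$.

\begin{proposition}\label{ample}
$K_W$ is ample and $K_W^2=6$.
\end{proposition}
\begin{proof}
Write $\sum_G$ for the sum of the three translates. By adjunction,
$$\pi^*K_W=K_X+\sum\nolimits_G\Big(\tfrac78A+\sum_{j=1}^6\tfrac{7-j}8E_j\Big),$$
so $K_W\cdot E_7=7/8$ and $K_W\cdot E'=3/4$. We also have
\begin{align*}
K_X&=\rho^*K_P+\sum\nolimits_G\Big(E'+\sum_{j=1}^7jE_j\Big),\\
\rho^*(C_0+C_1+C_2)&=\sum\nolimits_G\Big(A+2E'+\sum_{j=1}^7(2j+1)E_j\Big).
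\end{align*}
Therefore $3K_W\sim\sum_G(E'+6E_7)$, and $K_W^2=\frac34+\frac{42}8=6$. The pull-back of this effective divisor has support $\rho^{-1}(C_0\cup C_1\cup C_2)$, which meets every curve on $X$. Ampleness follows from Nakai's criterion.
\end{proof}

\begin{proposition}\label{cl}
The class group $\Cl(W)$ is torsion-free.
\end{proposition}
\begin{proof}
This group is the quotient of $\Pic X$ by the components of $D$, so we must show that these are independent modulo every prime $l$. Take a relation modulo $l$. Intersecting with the $(-2)$-curves shows that its coefficients on $B^iE_6,\dots,B^iE_1,B^iA$ have the form $c_i,\dots,6c_i,7c_i$. Intersecting with $B^iA$ gives $64c_i=0$, so we may assume $l=2$. Intersecting with $B^iE_7$ gives $8c_i+7c_{i+1}=0$. Hence all the $c_i$ vanish.
\end{proof}

\section{Logarithmic derivations}

Let $S_X=\Theta_X(-\log D)$, and let $S_P\subset\Theta_P$ be the sheaf of vector fields tangent to the three cubics. The latter is reflexive, hence locally free. Each $\gamma_i$ is an immersion, with normal bundle $N_i\cong\cO_{\PP^1}(7)$.

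Near $p_0$, use coordinates in which the branches are $a=0$, $b=0$ and $b=a^7$. Normal fields $\alpha(b)\dd_a$, $\beta(a)\dd_b$, $\beta'(a)\dd_b$ on these branches come from one vector field exactly when
\begin{equation}\label{local}
\beta'-\beta+7\alpha(0)a^6\equiv0\pmod{a^7}.
\end{equation}
There is no condition at an ordinary double point. We obtain an exact sequence
\begin{equation}\label{four}
0\to S_P\to\Theta_P\to\bigoplus_i\gamma_{i*}N_i\to\bigoplus_iQ_i\to0,
\end{equation}
in which $Q_i$ is supported at $p_i$ and is identified with $N_{i+1}/(t-2)^7N_{i+1}$.

\begin{lemma}\label{compare}
$R\rho_*S_X=S_P$ and $R\pi_*S_X=\Theta_W$. In particular, $S_P$, $S_X$ and $\Theta_W$ have the same cohomology.
\end{lemma}
\begin{proof}
The blow-ups over $p_i$ are toric for the divisor $ab=0$. Hence sections of $S_P$ lift to $X$ and are tangent to the exceptional curves. The same holds at the double points, so $\rho_*S_X=S_P$. By \eqref{four}, $\chi(S_P)=8-24+21=5$. There are $24$ blow-ups, so $\chi(\Theta_X)=8-48$. Subtracting the Euler characteristics of the normal bundles of the components of $D$ gives $\chi(S_X)=-40+3(9+6)=5$. Thus the finite length sheaf $R^1\rho_*S_X$ vanishes.

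For $\pi$, use the toric model, with coordinates $u,v$ of weights $1,7$ modulo $64$. The module $\Theta_W$ is generated by $u\dd_u$, $v\dd_v$, $v^{55}\dd_u$ and $u^7\dd_v$. The exceptional valuations take the values $(1+9j,\,7-j)/64$ on $(u,v)$, for $0\le j\le6$. They are non-negative on $v^{55}/u$ and $u^7/v$, so $\pi_*S_X=\Theta_W$. Finally, $u\dd_u$ and $v\dd_v$ span a copy of $\cO_X^2$ in $S_X$, with quotient supported on two non-complete curves. Hence $R^1\pi_*S_X=0$.
\end{proof}

We record a normal field on $C$, given by a variation $\dot\gamma(t)$ of $\gamma(t)$, by the function
$$\nu(t)=\nabla F(\gamma(t))\cdot\dot\gamma(t),\qquad
\nabla F(\gamma(t))=(t^5-2t^2,\ t-2t^4,\ t^3).$$
Then $H^0(N_0)$ is the span of $t,t^2,\dots,t^8$. Normal fields on $C_i$ are recorded in the same way, after transport by $B^{-i}$.

Let $\g=H^0(\Theta_P)$, the space of $3\times3$ matrices modulo scalars. A matrix $m$ gives $\nu_m=\nabla F(\gamma)\cdot m\gamma=\sum m_{ij}\nu_{ij}$, where
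\begin{equation}\label{table}
(\nu_{ij})=\begin{pmatrix}
t^6-2t^3&t^7-2t^4&t^8-t^5-2t^2\\
t^2-2t^5&t^3-2t^6&t-t^4-2t^7\\
t^4&t^5&t^3+t^6\end{pmatrix}.
\end{equation}
So $\g\to H^0(N_i)$ is an isomorphism for each $i$. Since $B$ has distinct eigenvalues, the map
$$\Tr:\g\to k^2,\qquad \Tr(m)=(\tr mB,\ \tr mB^{-1}),$$
is an isomorphism on $\g^G$ and is zero on the other eigenspaces of $G$.

By \eqref{table}, $t(t-2)^7=t^8+t^7+4t^6+3t^3+3t^2+2t$ equals $\nu_n$, where, modulo scalars,
\begin{equation}\label{n}
n=\begin{pmatrix}2&0&1\\0&0&2\\2&1&2\end{pmatrix},\qquad
BnB^{-1}=\begin{pmatrix}0&1&3\\1&0&0\\2&0&0\end{pmatrix}.
\end{equation}
One has $\Tr(n)=0$. Hence the three conjugates of $n$ sum to zero, and they span a plane $\n\subset\g$.

\begin{proposition}\label{coh}
\begin{enumerate}
\item $H^0(S_X)=0$.
\item $H^1(S_X)$ has dimension $1$, and $G$ acts trivially on it.
\item $H^2(S_X)=\g/\n$, and $\Tr$ identifies its $G$-invariant part with $k^2$.
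\end{enumerate}
In (3), the element of $Q_i$ given by the normal component of $m\in\g$ along $C_{i+1}$ maps to the class of $m$.
\end{proposition}
\begin{proof}
The last three sheaves in \eqref{four} have no higher cohomology, and $Q_{i-1}=\g/k\cdot B^inB^{-i}$. So $H^*(S_P)$ is the cohomology of
$$\g\to\g^3\to Q_0\oplus Q_1\oplus Q_2 ,$$
where the first map is the diagonal and the second is $(m_i)\mapsto(m_{i+1}-m_i)$. The middle cohomology is the space of relations among the conjugates of $n$. Summation identifies the cokernel with $\g/\n$.
\end{proof}

\section{Equisingular deformations}

A deformation of $W$ over an Artin $\Lambda$-algebra is \emph{equisingular} if near each singularity it is \'etale locally the toric model over that algebra. Consider the small extension
$$\Lambda_2=\Lambda[\ep]/(25,\,5\ep,\,\ep^3)\longrightarrow\Lambda_1=k[\ep]/(\ep^2).$$
Its kernel $I$ is a $k$-vector space with basis $5,\ep^2$.

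\begin{proposition}\label{es}
There is an equisingular deformation $W_1$ of $W$ over $\Lambda_1$ with the following property. The obstruction to extending it equisingularly over $\Lambda_2$ is $G$-invariant, and its image under $\Tr$ is a non-zero multiple of
$$(1,0)\otimes5+(3,3)\otimes\ep^2\ \in\ k^2\otimes I .$$
\end{proposition}

We first deform the pair $C_0,C_1$.

\begin{lemma}\label{Bt}
There are lifts $\tilde B\in \mathrm{GL}_3(\Lambda_2)$ of $B$ and $s\in\Lambda_2$ of $2$ such that $\tilde B\gamma(s)=(0:0:1)$, the polynomial $F(\tilde B\gamma(t))$ is divisible by $(t-s)^8$, and
$$\tr\tilde B=5+3\ep^2,\qquad\tr\tilde B^{-1}=2\ep^2 .$$
\end{lemma}
\begin{proof}
Put $r=2+\ep$, $\lambda=1-r^3$ and $\kappa=\lambda/(1+\lambda)$. Let $s$ be the cube root of $\lambda$ lifting $2$, and now write $t=s(1+e)$. Define linear forms $X_0,Y_0,Z_0$ by
$$(1+\lambda)\begin{pmatrix}X_0\\Y_0\\Z_0\end{pmatrix}=
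\begin{pmatrix}1-2\lambda&3\lambda&-1\\ \lambda-2&1-2\lambda&1\\3\lambda&-3\lambda&1\end{pmatrix}
\begin{pmatrix}x/s\\y/s^2\\z\end{pmatrix}.$$
Their values on $\gamma$ are $e-\kappa e^3$, $e^2+\kappa e^3$ and $1+\kappa e^3$. Set
$$c_1=\frac{\kappa(3-5\kappa)}{1-2\kappa},\quad c_2=2c_1-\kappa,\quad
c_3=c_1^2-2\kappa+\kappa^2,\quad h=\frac{rs}{1+\lambda},$$
so that $h^3=\kappa(1-\kappa)(1-2\kappa)$. Let $X_1=X_0+c_1Y_0$ and $Z_1=Z_0+c_2X_0+c_3Y_0$. On $\gamma$ we have, modulo $e^5$,
\begin{align*}
X_1^2/Y_0&\equiv1+c_2e+c_3e^2+\kappa(c_1^2-2c_1+2\kappa-\kappa^2)e^3+\kappa^2(1-\kappa)^2e^4,\\
Y_0^2/X_1&\equiv e^3+(2\kappa-c_1)e^4 .
\end{align*}
Hence $X_1^2/Y_0+h^3Y_0^2/X_1\equiv Z_1$, and $F(X_1,hY_0,Z_1/h)$ is divisible by $e^8$. Let $\tilde B$ be the matrix of the three forms $(1+\lambda)(X_1,hY_0,Z_1/h)$. In the residue field, $\lambda=3$, $\kappa=2$, $(c_1,c_2,c_3)=(3,4,4)$ and $h=1$, so $\tilde B$ lifts $B$.

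Let $N$ be the matrix of $(1+\lambda)(X_1,Y_0,Z_1)$ with respect to $x/s,y/s^2,z$. Then $s\tilde B$ is conjugate to $\mathrm{diag}(1,h/s,s/h)N$. The diagonal entries of $N$ are
$$\frac{1-8\lambda+6\lambda^2}{1-\lambda^2},\qquad1-2\lambda,\qquad
\frac{1-7\lambda+13\lambda^2-7\lambda^3+\lambda^4}{(1-\lambda^2)^2},$$
and their cofactors are
$$\frac{1-5\lambda+2\lambda^2}{1-\lambda},\qquad
\frac{1-4\lambda+5\lambda^2-\lambda^3}{(1+\lambda)(1-\lambda)^2},\qquad(1+\lambda)^2 .$$
Therefore $s(1+\lambda)r^7\tr\tilde B$ and $s^2r^7\det\tilde B\cdot\tr\tilde B^{-1}$ equal, respectively,
\begin{gather*}
r^{12}+2r^{11}+6r^{10}+3r^9-r^8-4r^7-2r^6-r^4-2r^3+1,\\
-r^{11}+2r^{10}+r^9+2r^8+r^7+2r^6-2r^4-3r^3+1 .
\end{gather*}
At $r=2$ these polynomials take the values $14945$ and $1225$. At $r=2+\ep\in\Lambda_2$ they equal $20+2\ep^2$ and $3\ep^2$. The factors in front of the two traces both reduce to $4\in k$, which gives the stated values.
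\end{proof}

\begin{proof}[Proof of Proposition \ref{es}]
Near the node, write the equation of $C$ over $\Lambda_2$ as $ab=0$. On $\tilde BC$, the function $a$ is $t-s$ times a unit, so $b$ is $a^7$ times a unit. Thus $C\cup\tilde BC$ still has the local form $ab(b-a^7)=0$.

Choose a matrix $m$ with entries in $I$ and $\Tr(m)=(5+3\ep^2,\,3\ep^2)$, and put $B'=(1-m)\tilde B$. Then $B'$ and its inverse have trace zero, so $B'^3$ is a scalar. Modulo $I$, the curve $C\cup B'C\cup B'^2C$ is therefore a locally trivial deformation of $C_0\cup C_1\cup C_2$. The blow-ups of Section 2 extend to it, and give a deformation of $(X,D)$ over $\Lambda_1$.

Over $\Lambda_2$, this curve becomes locally trivial near $p_i$ once the branch $C_{i+1}$ is moved by the vector field $B^imB^{-i}$. These local corrections give an element of $\bigoplus Q_i\otimes I$. On overlaps, the corrections differ by normal components of vector fields. These vector fields are gluing maps for the corrected local liftings, and their coboundary is the obstruction cocycle. So, up to sign, the obstruction to extending $(X,D)$ is the image of our element under the two connecting maps of \eqref{four}. By Proposition \ref{coh} it is $\pm\sum_iB^imB^{-i}$, on which $\Tr$ takes the value $\pm3\Tr(m)$.

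By Lemma \ref{compare}, $S_X$ has no higher cohomology over an affine open subset of $W$. Over such a set, liftings of $(X,D)$ exist and are unique up to isomorphism, and near $D$ they are the toric ones. They contract to equisingular liftings of $W$. This defines $W_1$, and identifies its obstruction with that of $(X,D)$.
\end{proof}

\section{The smoothing parameter}

Let $o\in W$ be the image of $A$, with complete local ring $k[[u,v]]^{\Z/64}$. Its index one cover has coordinates $x_1=u^8$, $x_2=v^8$, $x_3=uv$. The first-order deformation $x_1x_2=x_3^8+\sigma$ is trivialized by $x_1^{-1}\dd_{x_2}$ on $u\ne0$, and by $x_2^{-1}\dd_{x_1}$ on $v\neq0$. Up to a non-zero constant, its class on the punctured spectrum is therefore the \v Cech cocycle
$$\theta=(uv)^{-8}(u\dd_u-v\dd_v).$$
The obstruction to globalizing it, while keeping the other two singularities, is the image $\xi$ of $\theta$ under $H^2_o(\Theta_W)\to H^2(\Theta_W)$.

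\begin{proposition}\label{xi}
In $H^2(\Theta_W)=\g/\n$, the element $\xi$ is a non-zero multiple of the class of
$$m_\xi=\begin{pmatrix}3&0&0\\0&4&3\\0&0&1\end{pmatrix}.$$
\end{proposition}

The proof is a calculation with residues. By Serre duality and Lemma \ref{compare}, the dual of $H^2(\Theta_W)$ is
$$H^0(P,S_P^*\otimes K_P)=H^0(X,S_X^*\otimes K_X).$$
An element $\eta$ of this space pairs with a meromorphic vector field $V$ to give a meromorphic $2$-form $\langle\eta,V\rangle$. For a branch $\Gamma$ of a curve at a point, let $[V]_\Gamma\in H^2(\Theta_W)$ be the functional sending $\eta$ to the iterated residue of $\langle\eta,V\rangle$, taken first along $\Gamma$ and then at the point. We use the two reciprocity laws \cite{Pa}:
\begin{enumerate}
\item[(R1)] the residues along all branches through a point sum to zero;
\item[(R2)] the residues along a complete curve, at all its branches, sum to zero.
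\end{enumerate}

Suppose $\Gamma$ is a branch of a cubic $C_i$ and $V$ has no pole along $\Gamma$. Then $[V]_\Gamma$ depends only on the normal component $\nu$ of $V$, and we also write $[\nu]_\Gamma$. If $\nu$ is regular at the point, this is the class defined by \eqref{four}, up to one overall sign.

We use the subscripts $0,\infty,2$ for the branches of $C_0$ at $t=0,\infty,2$, and the subscript $1$ for the branch of $C_1$ at $p_0$. By \eqref{local}, a normal field has class zero if it vanishes to order $7$ on one of the branches $0,1,2$, or to order $1$ on the branch $\infty$. At any other point of a cubic, every regular normal field has class zero.

Work in the chart $z=1$. Since $F=(x-y^2)(y-x^2)-x^2y^2$, we can factor $F=ab$ formally at $p_0$, with
\begin{equation}\label{ab}
a\equiv x-y^2,\qquad b\equiv y-x^2\pmod{(x,y)^3}.
\end{equation}
We can also arrange that $b=1/t$ on the branch $a=0$. On $C_1$, the function $b$ is $a^7$ times a unit.

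\begin{lemma}\label{step1}
There is a power series $\phi(b)=1-14b+\cdots$ such that $\xi$ is a non-zero multiple of
$$\Big[\frac{\phi}{a}\,\dd_b-\frac{\phi-b\phi'}{b}\,\dd_a\Big]_\infty .$$
\end{lemma}
\begin{proof}
Put $\zeta=(uv)^8$ and $w=u^7/v$. Then $\zeta$ vanishes simply along $A$, and $w$ restricts to a coordinate on $A$, with its zero at $A\cap E_1$ and its pole on $v=0$. In the coordinates $(\zeta,w)$ we have $\theta=8\zeta^{-1}w\dd_w$. After a substitution $v\mapsto cv+c'u^7$ we may assume $w|_A=1/t$.

The value of $\xi$ on $\eta$ is the residue of $\langle\eta,\theta\rangle$ along $v=0$, at the point where this curve meets $A$. The form has at most a simple pole along $A$, and its Poincar\'e residue is regular away from $t=0,\infty$. So (R1) and (R2) on $X$ give $\xi=\pm[\theta]_\infty$. This class depends only on $\theta$ modulo logarithmic fields regular along $A$. Hence it depends only on $w|_A$ and the conormal section $d\zeta|_A$.

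The function $\zeta$ has order $2$ on $E_1$ and order $8$ on $v=0$. So $d\zeta|_A$ has divisor $2(\infty)+8(0)$. On the other hand, the total transform of $C_0$ shows that $d(F/z^3)|_A$ has divisor $2(\infty)+8(0)+\mathrm{div}\,\phi$, where
$$\phi=\frac{(t-2)^7(t^2-1)}{(1+t^3)^3}=1-\frac{14}t+\cdots .$$
Up to a constant factor, we may thus replace $(\zeta,w)$ by $(ab/\phi(b),\,b)$. Rewriting $\zeta^{-1}w\dd_w$ in the coordinates $(a,b)$ gives the formula.
\end{proof}

\begin{lemma}\label{step2}
$\xi$ is a non-zero multiple of
$$[x^{-1}\dd_y]_0+[(b^{-1}-2)\dd_a]_\infty+[x^{-1}\dd_y]_1 .$$
\end{lemma}
\begin{proof}
We have $\phi-b\phi'\equiv1\pmod{b^2}$. By (R1) at $p_0$, the negative of the class in Lemma \ref{step1} is therefore
$$[a^{-1}\phi\,\dd_b]_0+[a^{-1}\phi\,\dd_b]_1+[b^{-1}\dd_a]_\infty .$$
Call two vector fields equivalent if their normal components agree modulo $a^7$ on both branches $0$ and $1$. On these branches $b$ is divisible by $a^7$, and the normal component of $\dd_a$ is divisible by $a^6$. More precisely, $\dd_a$ is equivalent to $-7(b/a)\dd_b$. Hence $a^{-1}\phi\,\dd_b$ is equivalent to $a^{-1}\dd_b+2\dd_a$.

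By \eqref{ab}, $x\equiv a(1+g_1)\pmod{b^2}$ and $\dd_y=(1+g_2)\dd_b+(g_3-2b)\dd_a$, with all $g_j\in(a,b)^2$. It follows that $a^{-1}\dd_b$ is equivalent to $x^{-1}\dd_y+V$, where $V$ is regular and vanishes at $p_0$. Finally, (R1) gives
$$[2\dd_a+V]_0+[2\dd_a+V]_1=-[2\dd_a+V]_\infty=-[2\dd_a]_\infty .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{xi}]
We express the terms of Lemma \ref{step2} by the functions $\nu$ of Section 3. The first is $(1-2t^3)(1+t^3)^2=1-3t^6-2t^9$, and it matters only modulo $t^8$. The second is $t^9-2t^8$ plus terms of degree at most $7$, which do not matter. So both are represented by
$$\nu=1-3t^6-2t^8+t^9 ,$$
and by (R2) their sum is $[-\nu]_2$. This equals $[\nu_1]_2$, where
$$\nu_1=(t^2+3)(t-2)^7-\nu=4t+t^2+3t^3+3t^4+2t^5+t^6+2t^7+3t^8 .$$

For the third term, the variation of $B\gamma=(x,y,z)$ is $(0,z^2/x,0)$. By \eqref{Bg}, $x=2(t-2)(t^2+2)$ and $z=1+4t+3t^2+t^3$. The product of $\nabla F(\gamma)$ with the second column of $B^{-1}$ is $3t+t^3-t^4$. So the term is represented by
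$$\frac{(3t+t^3-t^4)(1+4t+3t^2+t^3)^2}{2(t-2)(t^2+2)}
=\frac{4t^8}{t-2}+\nu_2+\frac{t(t+2)(t-2)^7}{2(t^2+2)},$$
where
$$\nu_2=3t+2t^2+3t^3+t^4+3t^5+2t^6 .$$
The last fraction has class zero at $t=2$. So does $4t^8/(t-2)$, by (R2), since it has class zero at all other points.

By \eqref{table}, $\nu_1=\nu_{m_1}$ and $\nu_2=\nu_{m_2}$, with
$$m_1=\begin{pmatrix}1&0&3\\2&0&4\\2&4&0\end{pmatrix},\quad
m_2=\begin{pmatrix}3&1&0\\2&0&3\\1&2&4\end{pmatrix},\quad
Bm_2B^{-1}=\begin{pmatrix}2&0&2\\3&4&4\\3&1&1\end{pmatrix}.$$
By Proposition \ref{coh}, the total class is that of $m_1+Bm_2B^{-1}=m_\xi$.
\end{proof}

\begin{corollary}\label{indep}
The three translates of $\xi$ are linearly independent, and $\Tr(\xi)$ is a non-zero multiple of $(2,4)$.
\end{corollary}
\begin{proof}
One has $\Tr(m_\xi)=(2,4)$, so the $G$-module generated by $\xi$ contains the trivial character. Next,
$$Bm_\xi B^{-1}-m_\xi=\begin{pmatrix}1&2&0\\1&2&0\\3&1&2\end{pmatrix}.$$
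This is not in $\n$, since by \eqref{n} every element of $\n$ has equal entries in positions $(1,2)$ and $(2,1)$. So a non-trivial character occurs as well. The module is defined over $\mathbb F_5$, where the two non-trivial characters are conjugate. Hence all three characters occur.
\end{proof}

\section{$\Q$-Gorenstein deformations}

Let $\mathfrak W$ be the index one covering stack of $W$. It is a proper tame Deligne--Mumford stack, locally a hypersurface, and $\Q$-Gorenstein deformations of $W$ are by definition deformations of $\mathfrak W$ (cf.\ \cite{Ha}, Section 3). Their infinitesimal automorphisms, tangent space and obstructions are given by $T^i=\mathrm{Ext}^i(\Omega^1_{\mathfrak W},\cO_{\mathfrak W})$ for $i=0,1,2$ \cite{Il}.

The invariant part of the Tjurina algebra $k[x_3]/(x_3^7)$ is spanned by $1$. So each singularity has the versal deformation \eqref{wahl}, with $n=8$, and the local-to-global spectral sequence gives $T^0=H^0(\Theta_W)$ and
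\begin{equation}\label{lg}
0\to H^1(\Theta_W)\to T^1\to k^3\to H^2(\Theta_W)\to T^2\to0 .
\end{equation}
Up to non-zero constants, the basis vectors of $k^3$ map to the translates of $\xi$.

\begin{theorem}\label{univ}
$W$ has a universal $\Q$-Gorenstein deformation, with base ring $R\cong\Lambda[\sqrt5]$. At each singularity the parameter $\sigma\in R$ is $5$ times a unit.
\end{theorem}
\begin{proof}
By Proposition \ref{coh}, Corollary \ref{indep} and \eqref{lg}, we have $T^0=0$, the space $T^1$ is a line on which $G$ acts trivially, and
$$(T^2)^G=k^2/k\cdot(2,4).$$
So a universal ring $R$ exists. The group $G$ has order prime to $5$ and acts trivially on $T^1$, so it acts trivially on $R$. Thus $R$ is also the universal ring of $[\mathfrak W/G]$, whose obstruction space is the line $(T^2)^G$. It follows that $R$ is a power series ring in one variable over $\Lambda$, modulo at most one relation.

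Identify $(T^2)^G$ with $k$ by $(c,c')\mapsto c+2c'$. By Proposition \ref{es}, the obstruction to extending $W_1$ to any $\Q$-Gorenstein deformation over $\Lambda_2$ is a non-zero multiple of
$$5+9\ep^2=5-\ep^2\in I .$$
In particular, $W_1$ does not extend over $k[\ep]/(\ep^3)$, so it is non-trivial and spans $T^1$. We may then write $R=\Lambda[[\ep]]/(g)$, with the obvious map $R\to\Lambda_1$ classifying $W_1$.

For a subspace $I'\subset I$, the deformation $W_1$ extends over $\Lambda_2/I'$ exactly when $g$ maps into $I'$. So, after multiplying $g$ by a unit,
$$g\equiv\ep^2-5\pmod{(25,\,5\ep,\,\ep^3)} .$$
By Weierstrass preparation, $R$ is a ramified quadratic extension of $\Lambda$. As $k$ is algebraically closed, $R\cong\Lambda[\sqrt5]$.

Let $\m$ be the maximal ideal of $R$. By symmetry, the three parameters $\sigma$ have the same valuation. They lie in $\m^2$, because $W_1$ is equisingular. Over $R/\m^3=\Lambda_2/(\ep^2-5)$, the equisingular obstruction of Proposition \ref{es} is a non-zero multiple of $(4,3)\otimes5$, and so does not vanish. Hence $\sigma\notin\m^3$.
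\end{proof}

The eighth power of the relative dualizing sheaf descends to a line bundle on the coarse formal family, and it is ample on $W$. By Grothendieck's existence theorem, the family comes from a flat projective $R$-scheme $\mathcal W$. Let $Y$ be its geometric generic fibre. The algebraic closure of the fraction field of $R$ is isomorphic to $\C$, so we may regard $Y$ as a complex surface. The next three lemmas prove the Main Theorem.

\begin{lemma}
$Y$ is smooth and connected, $K_Y$ is ample, $K_Y^2=6$, and $p_g=q=0$.
\end{lemma}
\begin{proof}
A singular point of $Y$ would specialize to one of the three singular points of $W$. There $\mathcal W$ has the form \eqref{wahl} with $\sigma\ne0$. The generic fibre of this hypersurface is smooth, and $\Z/8$ acts freely on it. So $Y$ is smooth. The other statements follow from Proposition \ref{ample}, flatness and semicontinuity.
\end{proof}

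\begin{lemma}
$H_1(Y,\Z)=0$, and the intersection form of $Y$ is $\langle1\rangle\oplus3\langle-1\rangle$.
\end{lemma}
\begin{proof}
Since $q=0$, the group $H_1(Y,\Z)$ is finite and dual to the torsion of $\Pic Y$. A torsion line bundle on $Y$ is defined over the fraction field of a discrete valuation ring $R'$ finite over $R$. Extend it to a reflexive sheaf $\mathcal L$ on $\mathcal W_{R'}$. Then $\mathcal L$ is invertible away from the three singular points. Its class is torsion, because the special fibre is an integral principal divisor.

At a singular point, pull $\mathcal L$ back to the punctured spectrum of
$$R'[[x_1,x_2,x_3]]/(x_1x_2-x_3^8-\sigma).$$
By Dao's theorem \cite{Dao}, the punctured spectrum of a three-dimensional local hypersurface ring has torsion-free Picard group. So the pull-back is trivial, and the completion of $\mathcal L$ is an eigenspace of $\Z/8$ in this ring. In particular, $\mathcal L$ is Cohen--Macaulay.

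Hence $\mathcal L|_W$ is reflexive of rank one, with torsion class. It is trivial by Proposition \ref{cl}. Since $H^1(\cO_W)=0$, a generating section lifts, and $\mathcal L$ is trivial. Thus $H_1(Y,\Z)=0$.

The cohomology of $Y$ is then torsion-free. Noether's formula gives $b_2=4$, and $p_g=0$ gives signature $(1,3)$. There is only one unimodular form of that signature.
\end{proof}

\begin{lemma}
$H^1(Y,\Theta_Y)=0$.
\end{lemma}
\begin{proof}
Let $\mathfrak W_R$ be the index one covering stack of $\mathcal W$, and put
$$M=\mathrm{Ext}^1(\Omega^1_{\mathfrak W_R/R},\cO_{\mathfrak W_R}).$$
This is a finite $R$-module of rank $h^1(\Theta_Y)$, and $M/\m M$ embeds in $T^1$. Suppose $M\neq0$. Then some element of $M$ has non-zero image in $T^1$. By universality, it gives a $\Lambda$-derivation $\delta:R\to R/\m^2$ for which $\delta(\sqrt5)$ is a unit. This contradicts $2\sqrt5\,\delta(\sqrt5)=\delta(5)=0$.
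\end{proof}

\end{document}
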